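# Products of calibrated cones need not be area-minimizing

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the mass norm is not multiplicative on orthogonal products, which answers a question of Federer from 1969. We then solve the product problem for mass-minimizing currents in the negative. The product of two calibrated submanifolds, one of dimension three, can have a competitor with an arbitrarily small fraction of its area. Dimension three is the least possible. There are also two calibrated cones, each singular only at its vertex, whose product is not area-minimizing.

## 1. Introduction

For multivectors $\xi,\eta$ in Euclidean spaces $E,E'$, write $\xi\times\eta$ for their exterior product in $E\oplus E'$. Federer [F1, 1.8.4] showed that the mass norm satisfies
$$\|\xi\times\eta\|\le\|\xi\|\,\|\eta\|,$$
with equality when one factor is simple. He asked whether equality always holds; see also [F1, 4.1.8]. The geometric counterpart is the following long-standing question.

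> **Product problem.** Is the Cartesian product of two mass-minimizing currents mass-minimizing?

Here *mass-minimizing* refers to real normal competitors and *area-minimizing* to integral ones. A calibrated integral current has both properties.

**Previous results.**

- Morgan [M, Theorem 5.2] gave a positive answer in Euclidean spaces when one factor has dimension or codimension at most two. He also did so when both factors have dimension three, or both have codimension three.
- Zhang [Z3] showed that every oriented Lawlor cone has a calibration singular only at the origin, and that the product of two such cones is mass-minimizing. In [Z4, §4] he allows one factor to be any mass-minimizing cone, and records the general problem as open.
- Züst [Zü] disproved multiplicativity of the dual norm, the comass. He found a calibration $\Phi$ on $\mathbb R^{16}$ such that $\Phi\times\Phi$ has comass at least $294/256$. Thus the obvious candidate for a calibration of a product can fail. This decides neither Federer's question about mass nor the product problem, because another form might calibrate the product.

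**New results.** Both questions have negative answers.

**Theorem A.** *Let $r\ge1$ and $n=2r+1+2\binom{2r+1}{r}$. There are explicit nonzero $\xi\in\Lambda_3\mathbb R^{2n}$ and $\eta\in\Lambda_{n-3}\mathbb R^{2n}$, with rational coefficients, such that*
$$\|\xi\times\eta\|\le \frac{22}{\sqrt{r+1}}\,\|\xi\|\,\|\eta\|.$$

**Theorem B.** *For every $\varepsilon>0$ there is an $n$ for which the following hold.*

1. *There are compact embedded oriented submanifolds with boundary $M^3,N^{n-3}\subset\mathbb R^{2n}$, each calibrated by a constant form, and an integral current $R$ with*
$$\partial R=\partial(M\times N),\qquad \mathbf M(R)<\varepsilon\operatorname{vol}(M\times N).$$
2. *There are smooth metrics $g,g'$ on the torus $T^{2n}$ and closed connected embedded submanifolds $M^3\subset(T^{2n},g)$ and $N^{n-3}\subset(T^{2n},g')$, each calibrated by a smooth form, such that $M\times N$ is homologous to an integral cycle of mass less than $\varepsilon\operatorname{vol}(M\times N)$.*

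**Theorem C.** *There are Euclidean cones $C_1,C_2$ of multiplicity one, over closed embedded oriented submanifolds of spheres, with the following properties. Each $C_i$ is calibrated by a form that is smooth away from the origin, and hence is mass-minimizing. The cone $C_1\times C_2$ is not area-minimizing.*

By Morgan's theorem, dimension three in Theorem B(1) is optimal. Theorem C shows that Zhang's product theorem does not extend from Lawlor cones to all cones with a calibration singular only at the origin.

The ambient dimensions are very large, and we do not optimize them. The submanifolds in Theorem B(1) and the links in Theorem C have many components.

The idea behind Theorem A is to write a product of two multivectors as a weighted average of graphs of linear maps $E\to E'$. Züst used the diagonal plane to test comass, and similar test vectors occur in non-additivity results for entanglement [ZCH]. To bound mass we must also remove all unwanted components of the graphs. We do this by symmetry and by Cauchy's formula over $\mathbb C$, and then return to real scalars.

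## 2. Conventions

Let $E$ be a real or complex inner product space, with exterior powers taken over its field of scalars. We identify forms with multivectors and write $|\cdot|$ for the Euclidean norm. A *plane* is a unit simple multivector. Mass and comass are
$$\|\zeta\|=\min\Big\{\sum|\zeta_j|:\ \zeta=\sum\zeta_j,\ \zeta_j\text{ simple}\Big\},\qquad \|\psi\|^*=\max_{\Pi\text{ a plane}}|\psi(\Pi)|.$$
They are dual norms, so $|\zeta|^2\le\|\zeta\|\,\|\zeta\|^*$. We also use the standard inequality $\|\omega\wedge\psi\|^*\le|\omega|\,\|\psi\|^*$ for simple $\omega$.

If $E=E_1\oplus E_2$ is an orthogonal sum, every plane can be written as
$$\Pi=\bigwedge_a(c_av_a+s_aw_a),\qquad c_a,s_a\ge0,\quad c_a^2+s_a^2=1.\tag{2.1}$$
Here the $v_a\in E_1$ with $c_a\neq0$ are orthonormal, and so are the $w_a\in E_2$ with $s_a\ne0$. To see this, diagonalize the form $|\mathrm{pr}_{E_1}x|^2$ on the subspace spanned by $\Pi$.

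## 3. Mass is not multiplicative

Put $k=2r+1$, $m=\binom kr$ and $V=\mathbb C^k$. Let $A$ and $B$ be copies of $\Lambda_r\mathbb C^k$, with standard orthonormal bases $a_S$ and $b_S$. Then $E=V\oplus A\oplus B$ has complex dimension $n=k+2m$. Define
$$\varphi=\sum_{i=1}^k\varphi_i\in\Lambda_3E,\qquad \varphi_i=\sum_{S,T}\operatorname{sgn}(i,S,T)\;e_i\wedge a_S\wedge b_T .$$
The last sum is over ordered partitions of $\{1,\dots,k\}\setminus\{i\}$ into two $r$-element sets.

As a trilinear form on $V\times A\times B$, $\varphi$ is the exterior product $v\wedge a\wedge b\in\Lambda_k\mathbb C^k=\mathbb C$. Its number of terms is
$$\nu=|\varphi|^2=(r+1)m.$$

List the basis of $E$ as $x_1,\dots,x_n$. Let $*$ be the complex-linear map with $*x_I=\operatorname{sgn}(I,I^c)x_{I^c}$. It takes planes to planes, so it preserves mass and comass.

**Lemma 3.1.**

(a) $(\|\varphi\|^*)^2\le\sqrt3$.

(b) *If $q,Q_1,\dots,Q_k$ are unit vectors in a real Euclidean space and $\langle Q_i,Q_j\rangle=1/\sqrt3$ for $i\ne j$, then* $\big\|\sum_i\langle q,Q_i\rangle\varphi_i\big\|^*\le1$.

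*Proof.* Put $W=A\oplus B$ and write $\varphi_i=e_i\wedge\omega_i$. Define $\mu:\Lambda_2W\to V$ by $\mu(\zeta)=\sum_i\omega_i(\zeta)e_i$. For orthonormal $w=(a,b)$, $w'=(a',b')$ and any $v\in V$,
$$|v^{\mathsf T}\mu(w\wedge w')|=|v\wedge a\wedge b'-v\wedge a'\wedge b|\le|v|\,(|a||b'|+|a'||b|)\le|v|.$$
Hence $|\mu(\zeta)|\le|\zeta|$ for simple $\zeta$.

Write a 3-plane $\Pi$ as in (2.1) for $V\oplus W$, completing the $v_a$ and the $w_a$ to orthonormal triples. Its component in $V\otimes\Lambda_2W$ is $\sum\gamma_av_a\wedge\zeta_a$, where
$$\gamma_1=c_1s_2s_3,\qquad \zeta_1=w_2\wedge w_3,$$
and the other terms are obtained by cyclic permutation. We may assume $\gamma_1\ge\gamma_2\ge\gamma_3$.

Let $X$ and $Y$ be the $k\times3$ matrices with columns $v_a$ and $\mu(\zeta_a)$. Both are contractions; for $Y$ this holds because every linear combination of the $\zeta_a$ is simple. Given $\chi\in\mathbb R^k$, let $t_1\ge t_2\ge t_3$ be the three largest of the $|\chi_i|$. The singular values of $X^{\mathsf T}\operatorname{diag}(\chi)Y$ are at most $t_1,t_2,t_3$ respectively. Von Neumann's trace inequality gives
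$$\Big|\sum_i\chi_i\varphi_i(\Pi)\Big|=\big|\operatorname{tr}\big(\operatorname{diag}(\gamma)X^{\mathsf T}\operatorname{diag}(\chi)Y\big)\big|\le\sum_at_a\gamma_a.\tag{3.1}$$

Put $y_0=s_1s_2s_3$ and $y_1=s_1c_2c_3$, and define $y_2,y_3$ cyclically. Then
$$\frac2{\sqrt3}\sum_{a<b}\gamma_a\gamma_b=\frac2{\sqrt3}\,y_0(y_1+y_2+y_3)\le y_0^2+y_1^2+y_2^2+y_3^2.$$
The $\gamma_a^2$ and $y_a^2$ are distinct terms in the expansion of $\prod(c_a^2+s_a^2)=1$. Therefore
$$\sum_a\gamma_a^2+\frac2{\sqrt3}\sum_{a<b}\gamma_a\gamma_b\le1.\tag{3.2}$$
Multiplying by $\sqrt3$ gives $(\sum\gamma_a)^2\le\sqrt3$, and (a) follows from (3.1).

For (b), take $\chi_i=\langle q,Q_i\rangle$. Then $\sum t_a\gamma_a=\langle q,\sum\pm\gamma_aQ_{i_a}\rangle$ for three distinct indices $i_a$. This is at most $1$ by (3.2). ∎

The next lemma is the key estimate.

**Lemma 3.2.** $\|\varphi\times*\varphi\|\le e^{3/2}\sqrt k\;m\,\nu$.

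*Proof.* The group $SU(k)$ acts unitarily on $V$, $A$ and $B$, and fixes $\varphi$. We claim that $\varphi$ spans the invariants in $V\otimes A\otimes B\subset\Lambda_3E$. Invariance under diagonal matrices allows only monomials $e_i\wedge a_S\wedge b_T$ for which $\{i\},S,T$ partition $\{1,\dots,k\}$. The signed permutation matrices of determinant one permute these monomials transitively, up to sign. This proves the claim.

Let $x'_1,\dots,x'_n$ be the basis of a second copy of $E$. For $g\in SU(k)$ and $z\in\mathbb C^3$, let $g_z$ act on $V,A,B$ as $z_1g,z_2g,z_3g$. Consider its graph, the simple $n$-vector
$$Z(g,z)=\bigwedge_{\alpha=1}^n(g_zx_\alpha+x'_\alpha)=\sum_I(g_zx_I)\times*x_I .$$
The $n$ vectors in the product are orthogonal. So on the torus $|z_1|^2=1/k$, $|z_2|^2=|z_3|^2=1/m$ we have
$$\|Z(g,z)\|=(1+1/k)^{k/2}(1+1/m)^{m}\le e^{3/2}.$$

The coefficient of $z_1z_2z_3$ in $Z(g,z)$ is $\sum'(gx_I)\times*x_I$, where the sum is over the monomials of $V\otimes A\otimes B$. By Cauchy's formula its mass is at most $e^{3/2}\sqrt k\,m$.

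Now average over $g$. By the claim, $gx_I$ averages to $\varphi(x_I)\varphi/\nu$. The coefficient therefore averages to $\nu^{-1}\varphi\times*\varphi$, and averaging preserves the mass bound. ∎

To pass to real scalars, let $E_{\mathbb R}=\mathbb R^{2n}$ be the real space underlying $E$. For $p\ge1$ define $\mathcal R:\Lambda_pE\to\Lambda_pE_{\mathbb R}$ by
$$\mathcal R(u_1\wedge\dots\wedge u_p)=4^{1-p}\sum_{\substack{\epsilon_a\in\{\pm1,\pm i\}\\ \epsilon_1\cdots\epsilon_p=1}}(\epsilon_1u_1)\wedge_{\mathbb R}\dots\wedge_{\mathbb R}(\epsilon_pu_p).\tag{3.3}$$
The right side is real-multilinear and alternating. It is also unchanged when a factor $i$ is moved from one argument to another. So $\mathcal R$ is a well-defined real-linear map. We define it in the same way on $E\oplus E$.

**Lemma 3.3.** *The map $\mathcal R$ preserves mass. If $\zeta'$ has real coefficients in the basis $x_I$, then $\|\mathcal R\zeta\times\mathcal R\zeta'\|\le2\|\zeta\times\zeta'\|$.*

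*Proof.* By (3.3), $\mathcal R$ takes a complex plane to an average of real planes, so it does not increase mass. The natural map $\pi:\Lambda_pE_{\mathbb R}\to\Lambda_pE$ takes real planes to simple vectors of norm at most one, so it does not increase mass either. Since $\pi\mathcal R=\mathrm{id}$, the first assertion follows.

Group the terms of (3.3) according to the product of the phases belonging to the first factor. This gives
$$2\mathcal R(\zeta\times\zeta')=\mathcal R\zeta\times\mathcal R\zeta'-\mathcal R(i\zeta)\times\mathcal R(i\zeta').$$
Complex conjugation on the second copy of $E$ is a real isometry. It fixes $\mathcal R\zeta'$ and reverses the sign of $\mathcal R(i\zeta')$. Hence $\mathcal R\zeta\times\mathcal R\zeta'$ is the sum of $\mathcal R(\zeta\times\zeta')$ and its image under this isometry. ∎

**Proof of Theorem A.** Set $\xi=\mathcal R\varphi$ and $\eta=\mathcal R(*\varphi)$. By Lemmas 3.1(a) and 3.3,
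$$\|\xi\|\,\|\eta\|=\|\varphi\|^2\ge\nu^2/\sqrt3 .$$
Since $m=\nu/(r+1)$ and $k<2(r+1)$, Lemmas 3.2 and 3.3 give
$$\|\xi\times\eta\|\le\frac{2\sqrt2\,e^{3/2}}{\sqrt{r+1}}\,\nu^2.\tag{3.4}$$
Finally, $2\sqrt6\,e^{3/2}<22$. ∎

## 4. Products of calibrated submanifolds

For a compactly supported integral cycle $Z$ in Euclidean space, let $\operatorname{Fill}(Z)$ be the least mass of an integral current with boundary $Z$. We use the following theorem of Federer [F2, §5]:
$$\lim_{q\to\infty}q^{-1}\operatorname{Fill}(qZ)=\inf\{\mathbf M(R):\ R\text{ a real normal current},\ \partial R=Z\}.\tag{4.1}$$

A *family* is a map $x\mapsto S_x$ from a compact metric space to the integral currents of a fixed dimension in a fixed Euclidean ball. We require that it be continuous in the integral flat norm, that $\mathbf M(S_x)$ be continuous, and that $\mathbf M(\partial S_x)$ be bounded.

**Lemma 4.1.** *Let $S_x,T_y$ be families, and let $\mu,\mu'$ be finite positive measures on their parameter spaces. Suppose that $\bar S=\int S_x\,d\mu$ and $\bar T=\int T_y\,d\mu'$ satisfy*
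$$\mathbf M(\bar S\times\bar T)<\varepsilon\int\mathbf M(S_x)\,d\mu\int\mathbf M(T_y)\,d\mu'.$$
*Then, for some $a$ and $b$, there is a nonempty open set of tuples $(x_1,\dots,x_a,y_1,\dots,y_b)$ such that $S=\sum S_{x_i}$ and $T=\sum T_{y_j}$ satisfy*
$$\operatorname{Fill}(\partial(S\times T))<\varepsilon\sum_i\mathbf M(S_{x_i})\sum_j\mathbf M(T_{y_j}).\tag{4.2}$$

*Proof.* The boundary formula for products gives
$$\mathcal F(U\times T)\le\mathcal F(U)\,(\mathbf M(T)+\mathbf M(\partial T))$$
for both the real and the integral flat norm $\mathcal F$.

Approximate $\bar S$ and $\bar T$ by Riemann sums $S'$ and $T'$ with positive rational weights. The corresponding sums of masses approximate the two integrals in the hypothesis. Moreover $S'\times T'=\bar S\times\bar T+U+\partial U'$ with $\mathbf M(U)$ arbitrarily small, so $\bar S\times\bar T+U$ is a real filling of $\partial(S'\times T')$.

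Clear denominators, repeating parameters as necessary. This gives (4.2) with real fillings in place of integral ones. By (4.1), repeating each $x_i$ a large number $q$ of times gives (4.2) itself.

Both sides of (4.2) are continuous in the tuple, because $\operatorname{Fill}(\partial\,\cdot)$ is Lipschitz for the integral flat norm. ∎

**Proof of Theorem B(1).** Choose $r$ with $\|\xi\times\eta\|<\varepsilon\|\xi\|\|\eta\|$. Write $\xi=\sum c_jP_j$ with planes $P_j$, $c_j>0$ and $\sum c_j=\|\xi\|$. Choose a constant form $\alpha$ of comass one with $\alpha(\xi)=\|\xi\|$. It calibrates every $P_j$.

Let $\mathbb B$ be the closed unit ball of $\mathbb R^{2n}$. Consider the family of discs $(x+P_j)\cap\mathbb B$ for $x\in P_j^\perp\cap\mathbb B$, and give the $j$th parameter ball $c_j$ times Lebesgue measure. By Fubini's theorem, $\bar S$ is the constant multivector $\xi$ times Lebesgue measure on $\mathbb B$, and the integral of the masses is $\|\xi\|\operatorname{vol}\mathbb B$.

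Do the same for $\eta$. Since $\mathbf M(\bar S\times\bar T)=\|\xi\times\eta\|(\operatorname{vol}\mathbb B)^2$, Lemma 4.1 applies.

Both $3$ and $n-3$ are less than half of $2n$. So for a generic tuple the discs in each factor are nondegenerate and pairwise disjoint. Their unions are the required $M$ and $N$. ∎

*Remark.* The real Hodge star preserves the three masses in Theorem A. The same proof, without disjointness, therefore gives calibrated integral currents, one of codimension three, whose product is not area-minimizing. Morgan's codimension bound is thus optimal too.

For closed connected examples we use the gluing method of [Z1, Z3].

**Lemma 4.2.** *Let $\alpha$ be a smooth closed $p$-form of comass at most one on a closed Riemannian manifold $(X,g_0)$. Let $M^p$ be a closed connected oriented submanifold with $\int_M\alpha>0$, and let $U$ be a neighbourhood of $M$. Then there are a metric $g$, equal to $g_0$ outside $U$, and a $g$-calibration cohomologous to $\alpha$ that calibrates $M$.*

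*Proof.* Since $M$ is connected, $\alpha|_M+d\beta$ is a positive volume form for some form $\beta$ on $M$. Extend $\beta$ with compact support in $U$, and put $\alpha'=\alpha+d\beta$.

Near $M$, extend $TM$ to an oriented distribution $\mathcal V$ on which $\alpha'>0$. Let $\mathcal W$ consist of the vectors $w$ with $\alpha'(v_1,\dots,v_{p-1},w)=0$ for all $v_i\in\mathcal V$. It is a smooth complement of $\mathcal V$. Choose a metric $g_1$ near $M$ in which $\mathcal V\perp\mathcal W$ and $\alpha'$ is the volume form of $\mathcal V$. By [HL2, Lemmas 2.12 and 2.14], $\alpha'$ has comass one once $g_1|_{\mathcal W}$ is multiplied by a large constant.

Let $g_2=fg_0$, where $f\ge1$ equals $1$ outside $U$ and is large on the support of $\beta$. Then $\alpha'$ has $g_2$-comass at most one on $X$.

Interpolate between $g_1$ and $g_2$ with a cutoff supported in $U$, using $g_1$ near $M$. Convex combinations of metrics preserve the comass bound [Z3, §3], by log-concavity of the determinant. ∎

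**Proof of Theorem B(2).** Keep $\xi,\eta$ as above and let $X=\mathbb R^{2n}/\mathbb Z^{2n}$, so that $H_p(X;\mathbb Z)=\Lambda_p\mathbb Z^{2n}$.

We can write $\xi\times\eta$ as a sum of rational simple vectors whose norms add up to less than $\varepsilon\|\xi\|\|\eta\|$. To do so, approximate the terms of an optimal decomposition by rational simple vectors, and expand the small rational error in coordinate planes.

Multiply $\xi$ and $\eta$ by an integer so that they and all these terms become integral. Then the class $\xi\times\eta$ is represented in $X\times X$ by an integral sum $R$ of flat subtori with $\mathbf M(R)<\varepsilon\|\xi\|\|\eta\|$.

Represent $\xi$ and $\eta$ by closed connected embedded submanifolds $M$ and $N$, by taking disjoint translates of coordinate subtori and joining them with tubes. The set $(M\times X)\cup(X\times N)$ has dimension less than $3n$, while $\dim R=n$ and $\dim(X\times X)=4n$. After a generic translation, $R$ therefore avoids $(U\times X)\cup(X\times U')$ for some neighbourhoods $U$ of $M$ and $U'$ of $N$.

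Apply Lemma 4.2 in $U$ and in $U'$, starting from constant calibrations that attain the masses of $\xi$ and $\eta$. Then $M$ and $N$ become calibrated, with volumes $\|\xi\|$ and $\|\eta\|$. The mass of $R$ is unchanged. ∎

## 5. Products of cones

The proof of Theorem C has three steps. We first modify $\xi$ and $\eta$ so that each is an average of finitely many planes that are isolated, nondegenerate maxima of a calibration. We then realize all translates of these planes as tori in a sphere. Finally we construct one calibration that works for the cones built from any disjoint collection of these tori.

### 5.1. Isolating the planes

Let $F=F_0\oplus F_1\oplus\dots\oplus F_h$, where $F_0=E_{\mathbb R}$ and $F_1,\dots,F_h$ are copies of $\mathbb R^2$. Fix a degree $p_0$. A *split plane* is a product $\Pi\times q_1\times\dots\times q_h$ of a $p_0$-plane in $F_0$ and unit vectors $q_i\in F_i$. A *split form* is a linear combination of split planes.

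The following is a version of the torus lemma; see [DHM].

**Lemma 5.1.** *For any inner product making the $F_i$ mutually orthogonal, a split form attains its comass on a split plane.*

*Proof.* Apply (2.1) with $E_1=F_h$. At most two of the $c_a$ are nonzero, say $c_1$ and $c_2$. The component of the plane of degree one in $F_h$ is then a combination of two planes of the form $\Theta'\times q_h$, with coefficients $c_1s_2$ and $s_1c_2$. Since $c_1s_2+s_1c_2\le1$, the comass is attained on such a plane. Fix $q_h$ and use induction on $h$. ∎

Put $u^\delta=(\cos\delta,\sin\delta)$. For a finite set $I$ and $i\in I$, let $Q_i^\delta$ be the plane in $(\mathbb R^2)^I$ that is the product of $u^\delta$ in the $i$th factor and $u^0$ in all other factors. Then
$$\langle Q_i^\delta,Q_j^\delta\rangle=\cos^2\delta\qquad(i\ne j).$$
When $\delta=0$ all these planes coincide, and we call the common plane $Q^0$.

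We carry out the following construction twice:

- with $\psi_i=\varphi_i$ and $p_0=3$;
- with $\psi_i=*\varphi_i$ and $p_0=n-3$.

By (3.3), $\mathcal R$ takes each signed monomial of $\psi_i$ to the average of $2^{p_0-1}$ oriented real coordinate planes. List all these planes, for all $i$, as $P_j$ with $j\in J$. Let $i(j)$ be the index $i$ from which $P_j$ comes. The $P_j$ have three properties.

* **(P1)** Their average is $\xi/\nu$ in the first case and $\eta/\nu$ in the second.
* **(P2)** $\sum_{i(j)=i}\langle P_j,\Pi\rangle=\operatorname{Re}\psi_i(\pi\Pi)$, with $\pi$ as in Lemma 3.3.
* **(P3)** Two distinct $P_j$ share at most $p_0-2$ coordinate directions.

Property (P2) is checked on coordinate planes $\Pi$. For (P3), any two entries of $(i,S,T)$ determine the third. So distinct monomials of $\varphi$, and likewise of $*\varphi$, differ in at least two factors. Two planes coming from the same monomial differ in an even number of choices between $x_\alpha$ and $ix_\alpha$.

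Fix $\delta\in(0,\pi/4)$ with $\cos^2\delta=1/\sqrt3$, and let $\delta'>0$ be small. In $F=F_0\oplus(\mathbb R^2)^k\oplus(\mathbb R^2)^J$ define
$$\Theta_j=P_j\times Q^\delta_{i(j)}\times Q_j^{\delta'},\qquad\Omega=\sum_{j\in J}\Theta_j.$$
The $\Theta_j$ are orthonormal, so $\Omega(\Theta_j)=1$. Write $\Delta(\Theta)=\min_j|\Theta-\Theta_j|$.

**Lemma 5.2.** *There is $\kappa>0$ such that $\Omega(\Theta)\le1-\kappa\Delta(\Theta)^2$ for every split plane $\Theta$.*

*Proof.* Write $\Theta=\Pi\times q\times q'$ according to the three summands of $F$, and put $y_j=\langle\Pi,P_j\rangle\langle q,Q^\delta_{i(j)}\rangle$. By (P2) and Lemma 3.1(b), $|\sum y_j|\le1$. Since $\Omega(\Theta)=\langle q',\sum y_jQ_j^{\delta'}\rangle$, we get
$$\Omega(\Theta)^2\le\cos^2\delta'\Big(\sum y_j\Big)^2+\sin^2\delta'\sum y_j^2\le1-\sigma\sin^2\delta',$$
where $\sigma=1-\sum_j\langle\Pi,P_j\rangle^2$ is the sum of the squares of the remaining Plücker coordinates of $\Pi$.

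Thus $\epsilon:=1-\Omega(\Theta)\ge0$ and $\sigma=O(\epsilon)$. Here and below, implied constants do not depend on $\Theta$. Since $\Delta\le2$, it suffices to treat small $\epsilon$.

In that case some $j$ has $\langle\Pi,P_j\rangle^2\ge1/(2|J|)$, so $\Pi$ is the graph of a matrix over $P_j$. Up to sign and division by $\langle\Pi,P_j\rangle$, the matrix entries are the Plücker coordinates that differ from $P_j$ in exactly one direction. By (P3) they are $O(\sqrt\epsilon)$.

Again by (P3), for $l\ne j$ the number $|\langle\Pi,P_l\rangle|$ is bounded by the absolute value of a minor of order at least two of this matrix. It is therefore $O(\epsilon)$. Consequently
$$\langle\Theta,\Theta_j\rangle=\Omega(\Theta)-\sum_{l\ne j}\langle\Theta,\Theta_l\rangle\ge1-O(\epsilon),$$
which gives $|\Theta-\Theta_j|^2=O(\epsilon)$. ∎

Let $\hat\xi$ and $\hat\eta$ be the averages of the $\Theta_j$ in the two constructions.

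**Lemma 5.3.** *If $r$ is large and then $\delta'$ is small, $\|\hat\xi\times\hat\eta\|<1$.*

*Proof.* By continuity it suffices to treat $\delta'=0$. The last factor of $\Theta_j$ is then a fixed plane and can be dropped.

Put $c=\cos\delta$ and $s=\sin\delta$, so that $c>s$. With $v_\pm=(1,\pm1)/\sqrt2$,
$$u^\delta\times u^\delta-\cos2\delta\;u^0\times u^0=(s^2+cs)\,v_+\times v_++(s^2-cs)\,v_-\times v_- .$$
This has mass at most $2cs=\sin2\delta$. The same bound therefore holds for $Q_i^\delta\times Q^\delta_{i'}-\cos2\delta\;Q^0\times Q^0$, for all $i,i'$.

Multiply by the coordinate planes $P_j$ of the two constructions and average. By (P1),
$$\|\hat\xi\times\hat\eta\|\le\sin2\delta+\cos2\delta\;\|\xi\times\eta\|/\nu^2 .$$
The first term is a constant less than one. The second tends to zero as $r\to\infty$, by (3.4). ∎

Fix such $r$ and $\delta'$ from now on.

### 5.2. Tori in a sphere

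Consider either construction, and let $p$ be the degree of $\Omega$. We choose linear functionals $\lambda_1,\dots,\lambda_K$ on $F$ and positive numbers $\rho_1,\dots,\rho_K$. Each functional is supported on a single summand $F_i$.

* On $F_0=\mathbb R^{2n}$, take all $2^{2n}$ functionals $y\mapsto p_0^{-1/2}\sum_l\pm y_l$, each with $\rho^2=p_02^{-2n}$.
* On a factor $\mathbb R^2$ with angle $\vartheta\in\{\delta,\delta'\}$, take the two functionals with $\lambda(u^0)=1$ and $\lambda(u^\vartheta)=\pm1$, with $\rho^2=(1\pm\cos\vartheta)/2$.

Direct inspection gives $K>2p$ and
$$\sum_a\rho_a^2\lambda_a(x)^2=|x|^2,\qquad \big|\lambda_a|_{\Theta_j}\big|=1\quad\text{for all }a,j.\tag{5.1}$$
Here $\lambda_a|_{\Theta_j}$ is the restriction to the subspace spanned by $\Theta_j$. Taking the trace over this subspace gives $|\rho|^2=p$.

The torus $\mathbb T=\{z\in\mathbb C^K:|z_a|=\rho_a\}$ thus lies in the sphere of radius $\sqrt p$. By (5.1), the map $x\mapsto(\rho_ae^{i\lambda_a(x)})_a$ is an isometric immersion $F\to\mathbb T$. It is periodic along each of the $p$ unit vectors whose product is $\Theta_j$. It therefore maps that subspace onto a compact oriented flat subtorus $L_j$. We also consider all rotated copies $\tau L_j$, $\tau\in U(1)^K$.

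Identify each $\lambda_a$ with a vector of $F$, and define $\varpi:\mathbb R^K\to F$ by $\varpi(\theta)=\sum\rho_a^2\theta_a\lambda_a$. By (5.1), $\varpi$ is a left inverse of $x\mapsto(\lambda_a(x))_a$.

In polar coordinates $z_a=t_ae^{i\theta_a}$, the form $\alpha=\varpi^*\Omega$ has constant coefficients in the $d\theta_a$. So it is a well-defined closed form on $(\mathbb C\setminus\{0\})^K$. It restricts to the volume form of every $\tau L_j$.

**Lemma 5.4.** *On the sphere $|z|^2=p$, near $\mathbb T$, we have $\|\alpha\|^*\le1+C\operatorname{dist}(z,\mathbb T)^2$.*

*Proof.* The Euclidean metric is $\sum(dt_a^2+t_a^2d\theta_a^2)$. Through $\varpi$ it induces a quotient inner product $g_t$ on $F$, with
$$g_t^{-1}=\sum_a\rho_a^4t_a^{-2}\,\lambda_a\otimes\lambda_a .$$
The comass of $\alpha$ at $z$ is at most the $g_t$-comass of $\Omega$. The $F_i$ are mutually $g_t$-orthogonal. By Lemma 5.1, this comass is the maximum of $\Omega(\Theta)/G(\Theta,t)$ over Euclidean split planes $\Theta$, where $G(\Theta,t)=|\Theta|_{g_t}$.

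At $t=\rho$ the metric $g_t$ is Euclidean and $\partial g_t/\partial t_a=2\rho_a\lambda_a\otimes\lambda_a$. Hence $G(\Theta,\rho)=1$, and by (5.1)
$$\frac{\partial G}{\partial t_a}(\Theta_j,\rho)=\rho_a\big|\lambda_a|_{\Theta_j}\big|^2=\rho_a.$$
On the sphere $|t|=|\rho|$ we have $\sum\rho_a(t_a-\rho_a)=-\tfrac12|t-\rho|^2$. Taylor's formula, Young's inequality and Lemma 5.2 now give
$$\begin{aligned}G(\Theta,t)&\ge1-C\Delta(\Theta)|t-\rho|-C|t-\rho|^2\\&\ge1-\kappa\Delta(\Theta)^2-C'|t-\rho|^2\\&\ge\Omega(\Theta)-C'|t-\rho|^2 .\end{aligned}$$
Since $G\ge\frac12$ near $\mathbb T$ and $|t-\rho|=\operatorname{dist}(z,\mathbb T)$, the lemma follows. ∎

Rescale $\mathbb T$, the $L_j$ and $\alpha$ so that the sphere has radius one.

### 5.3. One calibration for all the cones

The next lemma uses Lawlor's idea of a calibration that vanishes outside a conical neighbourhood [L]. It also uses Zhang's idea of multiplying the link by a sphere of large dimension [Z2]. What matters here is that this dimension does not depend on the link.

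**Lemma 5.5.** *Let $Y$ be a closed submanifold of a unit sphere $\Sigma$. Let $\alpha$ be a smooth closed $p$-form near $Y$, $p\ge1$, with $\|\alpha\|^*\le1+C\operatorname{dist}(\cdot,Y)^2$. For $\ell\ge1$ and $L\subset Y$, put*
$$\hat L=(\sin\theta_0)L\times(\cos\theta_0)S^\ell,\qquad\theta_0=\arctan\sqrt{p/\ell}.$$
*For all large $\ell$ there is a calibration, smooth away from the origin, that calibrates the cone over $\hat L$ for every closed oriented submanifold $L\subset Y$ on which $\alpha$ is the volume form.*

*Proof.* Choose a smooth $f:\Sigma\to[0,1]$, supported in the domain of $\alpha$, with $f=1$ on $Y$ and $f\|\alpha\|^*\le1$. A cutoff times $(1+C\operatorname{dist}^2)^{-1}$ will do.

On the larger sphere use the coordinates $(x\sin\theta,y\cos\theta)$, with $x\in\Sigma$ and $y\in S^\ell$. Set
$$w(\theta)=\frac{\sin^p\theta\cos^\ell\theta}{\sin^p\theta_0\cos^\ell\theta_0},\qquad\beta=\sin^p\theta_0\cos^\ell\theta_0\;\alpha\wedge\operatorname{vol}_{S^\ell}.$$
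The form $\beta$ is closed, and $\|\beta\|^*\le\|\alpha\|^*/w$.

We have $w(\theta_0)=1$ and $w'(\theta_0)=0$. For large $\ell$, on the interval $|\theta-\theta_0|\le1/(2\sqrt\ell)$,
$$-(\log w)''=\frac p{\sin^2\theta}+\frac\ell{\cos^2\theta}\le A_1\ell,\tag{5.2}$$
with $A_1$ independent of $\ell$. Fix a smooth $b:\mathbb R\to[0,1]$, supported in $(-\frac12,\frac12)$, with $b(0)=1$ and $b(u)\le e^{-A_1u^2/2}$. Put
$$H=f(x)\,b\big(\sqrt\ell\,(\theta-\theta_0)\big).$$
By (5.2) the second factor is at most $w$. Hence $H\|\beta\|^*\le1$.

A nonnegative function $v$ with bounded Hessian on a complete manifold satisfies $|\nabla v|^2\le\text{const}\cdot v$, by Taylor's formula along geodesics. Apply this to $1-f$ and $1-b$, both of which are at most $1-H$. Since $\sin^{-2}\theta\le A_1\ell$ on the support of $H$, we obtain
$$|\nabla H|^2\le A_2\ell\,(1-H),$$
with $A_2$ independent of $\ell$.

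Let $s$ be the distance from the origin, and put $D=p+\ell+1$. Pull back $H$ and $\beta$ by radial projection and define
$$\Psi=d\big(s^DH^2/D\big)\wedge\beta,$$
extended by zero off the support of $H$. This form is smooth and closed away from the origin. When $\ell$ is so large that $4A_2\ell\le D^2$,
$$(\|\Psi\|^*)^2\le H^2+\frac{4|\nabla H|^2}{D^2}\le H^2+(1-H)\le1 .$$

Along the cone over $\hat L$ we have $H=1$ and $dH=0$. There $\Psi=s^{D-1}ds\wedge\beta$, which restricts to the volume form of the cone. ∎

A calibration that is singular only at the origin is coflat, so the cones it calibrates are mass-minimizing [HL1, Theorem II.4.9].

### 5.4. Proof of Theorem C

In each of the two constructions, apply Lemma 5.5 with $Y=\mathbb T$, as Lemma 5.4 allows. Fix the resulting $\ell$.

For the first construction, let $S_{j,\tau}$ be the part in the unit ball of the cone over $\widehat{\tau L_j}$. This is a family in the sense of Section 4, parametrized by $J\times U(1)^K$. On the $j$th component use Haar measure, normalized so that the integral of $\mathbf M(S_{j,\tau})$ is $1/|J|$. The total integral of the masses is then $1$.

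For fixed $j$, the tori $\tau L_j$ form a parallel foliation of $\mathbb T$. Hence the average $\bar S$ is the normalized volume measure of the truncated cone over $\hat{\mathbb T}$, multiplied by the multivector field
$$\partial_s\wedge\iota_z(\hat\xi)\wedge\vec S^{\,\ell}.$$
Here $\vec S^{\,\ell}$ is the unit tangent plane of the sphere factor, and $\iota_z$ is the isometric embedding of $F$ in the torus directions at $z$. The three factors lie in mutually orthogonal subspaces.

The second construction gives $\bar T$ in the same way, with $\hat\eta$ in place of $\hat\xi$. By Lemma 5.3,
$$\mathbf M(\bar S\times\bar T)\le\|\hat\xi\times\hat\eta\|<1.$$
So Lemma 4.1 applies with $\varepsilon=1$.

Since $K>2p$, generic rotated copies of the $L_j$ are pairwise disjoint. We may therefore choose the tuple in Lemma 4.1 so that, in each factor, the chosen tori form a closed embedded submanifold $L\subset\mathbb T$. The form $\alpha$ is the volume form of $L$.

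Let $C_1$ and $C_2$ be the cones over the two resulting submanifolds $\hat L$. They have multiplicity one and smooth embedded links. By Lemma 5.5 they are calibrated by forms smooth away from the origin.

By (4.2), the part of $C_1\times C_2$ in the product of the two unit balls has an integral competitor with the same boundary and strictly smaller mass. Hence $C_1\times C_2$ is not area-minimizing. ∎
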